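\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\INS}{\mbox{\sc Insert}}
\newcommand{\DEL}{\mbox{\sc Delete}}
\newcommand{\CONN}{\mbox{\sc Conn?}}
\newcommand{\SPROUT}{\mbox{\sc Sprout}}
\newcommand{\ADD}{\mbox{\sc Add}}
\newcommand{\REMOVE}{\mbox{\sc Remove}}
\newcommand{\PACK}{\mbox{\sc Pack}}
\newcommand{\MSF}{\operatorname{MSF}}

\begin{document}
\title{Worst Case Deterministic Dynamic Connectivity\\ and the Hadwiger Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic structure for dynamic connectivity and minimum spanning forests with $O(\log n)$ query time. Its worst case update time is $2^{O(\sqrt{\log h})}\log^2 n$ for as long as the graph has had no $K_h$ minor. The structure accepts arbitrary graphs, is not told $h$, and computes no separators. The update time is polylogarithmic whenever the Hadwiger number, the genus or the treewidth is at most $2^{O((\log\log n)^2)}$. A deterministic polylogarithmic bound for all graphs remains open.
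\end{abstract}

\section{Introduction}

The main open question about {\em Dynamic Connectivity} is whether a deterministic algorithm can process every operation in polylogarithmic time. The input is an $n$-vertex undirected graph $G=(V,E)$, initially without edges, and there are three operations.
\begin{description}[noitemsep]
\item[$\INS(u,v)$ : ] Add the edge $(u,v)$ to $G$.
\item[$\DEL(u,v)$ : ] Take the edge $(u,v)$ out of $G$.
\item[$\CONN(u,v)$ : ] Report whether $G$ has a path from $u$ to $v$.
\end{description}
In the weighted version one must also maintain the minimum spanning forest $\MSF(G)$.

Frederickson's topology trees~\cite{Fre85}, combined with sparsification~\cite{EGIN97}, give worst case update time $O(\sqrt n)$. Kejlberg-Rasmussen, Kopelowitz, Pettie, and Thorup~\cite{KKPT16} lowered this to $O(\sqrt{n(\log\log n)^2/\log n})$. Chuzhoy et al.~\cite{CGL20} then reached $n^{o(1)}$ by derandomizing an algorithm of Nanongkai, Saranurak, and Wulff-Nilsen~\cite{NSW17}. The later deterministic structures~\cite{GRST21,MP25} also take $n^{o(1)}$ time.

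Polylogarithmic bounds for general graphs rely on amortization~\cite{HK99,HLT01} or on randomization~\cite{KKM13,GKKT15}. Meierhans and Probst Gutenberg~\cite{MP25} recently gave a Las Vegas structure with polylogarithmic expected time per update. With Yeh~\cite{MPY26} they obtained randomized polylogarithmic worst case bounds for minimum spanning forests as well. Each of these two papers reduces the deterministic problem to a static task, to be solved in near-linear time. The tasks are a low-congestion embedding into a sparse subgraph and an expander decomposition, respectively. No deterministic near-linear algorithm is known for either.

Restricted graph classes do admit fast deterministic structures. Forests~\cite{ST83} and embedded planar graphs~\cite{EIT92} need $O(\log n)$ time per operation. For planar graphs whose embedding may change, the separator based sparsification of Eppstein, Galil, Italiano, and Spencer~\cite{EGIS96} takes $O(\log n)$ time per insertion and $O(\log^2 n)$ time per deletion. Table~\ref{table:prior} in the appendix collects these bounds.

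\subsection{New Results}

We bound the update time in terms of the {\em Hadwiger number}, the order of the largest clique minor. As in~\cite{KKPT16}, we assume that an upper bound $\hat m\le n^2$ on the number of edges is known.

\begin{theorem}\label{thm:main}
There is a deterministic structure that maintains the minimum spanning forest of an arbitrary dynamic graph and answers $\CONN$ queries in $O(\log n)$ time. For every $h\ge4$, as long as the graph has never contained a $K_h$ minor, its worst case times are
\[
2^{O(\sqrt{\log h})}\log n \ \mbox{ per insertion}\qquad\mbox{and}\qquad 2^{O(\sqrt{\log h})}\log^2 n\ \mbox{ per deletion},
\]
and it uses $2^{O(\sqrt{\log h})}(n+\hat m)$ space. The value of $h$ is not part of the input.
\end{theorem}

The contribution is the dependence on $h$. For constant $h$ the theorem matches the planar bounds of~\cite{EGIS96} and does not improve them. Carrying a separator based method over to growing $h$ in the direct way costs a factor polynomial in $h$, and so gives polylogarithmic time only for polylogarithmic $h$. Theorem~\ref{thm:main} gives polylogarithmic time up to $h=2^{O((\log\log n)^2)}$, and time $\log^{2+o(1)}n$ for every polylogarithmic $h$. The same statements hold with genus or treewidth in place of $h$, since each of them bounds the Hadwiger number.

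This falls short of settling the general problem. With $h=n+1$ we obtain $2^{O(\sqrt{\log n})}$ for all graphs. We regard that endpoint as a by-product, since it is close to what~\cite{MP25} and known short cycle decompositions would lead one to expect. Appendix~\ref{sect:large} shows that subgraph-closed classes with explicit clique minors of polynomial order are already as hard as general graphs.

The structure alternates between contracting paths and setting aside edges that lie on cycles, so that the number of changes grows only additively from level to level. This organization comes from~\cite{EGIS96,MP25}. We also use contracted paths as in~\cite{HLT01}, tree contraction~\cite{MR85}, and background rebuilding~\cite{OvL81}. The only static task left is to find many edge-disjoint cycles. We solve it by repeatedly joining walks in pairs, in the manner of the sieve of Blum, Kalai, and Wasserman~\cite{BKW03}. Related recursions appear in work on short cycle decompositions~\cite{CGP18,LSY19,PY19}, where their depth depends on $n$. The new step is a pairing rule that shrinks the pieces of {\em every} separator decomposition without increasing the number of edges between pieces (Lemma~\ref{lem:shrink}). The sieve therefore ends after $O(\sqrt{\log h})$ steps, although it never finds such a decomposition.

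\paragraph{Organization.}
Section~\ref{sect:high} reduces the problem to maintaining a small {\em skeleton} of the graph. Section~\ref{sect:structure} maintains the skeleton, assuming a cycle packing procedure. Section~\ref{sect:pack} and Appendix~\ref{sect:degree} supply that procedure.

\section{The High Level Algorithm}\label{sect:high}

We break ties so that edge weights are distinct. The graph $G$ is simple, but auxiliary graphs may have loops and parallel edges. A loop or a pair of parallel edges counts as a cycle, and a loop adds 2 to the degree of its vertex. The {\em size} of a multigraph $K$ is $|K|=|V(K)|+|E(K)|$. Recall that an edge is outside the minimum spanning forest exactly when it is the heaviest edge of some cycle.

Let $H$ be a subgraph of $G$ with vertex set $V$. A {\em skeleton} of $H$ is a multigraph $K$ with $V(K)\subseteq V$ and the following two properties.
\begin{itemize}[noitemsep]
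\item $H$ contains a subdivision of $K$. Thus each edge $\sigma$ of $K$ stands for a path $P(\sigma)$ of $H$ with the same ends, or for a cycle if $\sigma$ is a loop.
\item The other edges of $H$ form a forest, each tree of which meets the subdivision in at most one vertex.
\end{itemize}
The {\em label} of $\sigma$ is the heaviest edge of $P(\sigma)$, and we give $\sigma$ the weight of its label. Labels are stored and paths are not. Note that $G$ is a skeleton of itself, every skeleton is a minor of $G$, and the cycles of $H$ are exactly the subdivided cycles of $K$.

\begin{lemma}\label{lem:reduce}
Let $K$ be a skeleton of $H$. Deleting a vertex of degree at most 1, or suppressing a loopless vertex of degree 2, gives another skeleton of $H$. Deleting an edge with label $f$ gives a skeleton of $H-f$.
\end{lemma}

\begin{proof}
Suppression concatenates two paths and leaves the subdivision unchanged. When a leaf is deleted, its path and the trees hanging from that path become part of the tree at its neighbor. When an isolated vertex is deleted, its tree no longer meets the subdivision. Finally, $P(\sigma)-f$ consists of two paths, each of which becomes part of the tree at one end of $\sigma$.
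\end{proof}

\begin{lemma}\label{lem:replace}
Let $e=(u,v)\in\MSF(G)$, and suppose that $\MSF(G-e)=\MSF(G)-e+f$. Let $\MSF(G-e)\subseteq H\subseteq G-e$, and let $K$ be a skeleton of $H$ with $u,v\in V(K)$. Then $f$ is the label of an edge of $K$.
\end{lemma}

\begin{proof}
The graph $K+e$ is a skeleton of $H+e$. The latter contains $\MSF(G)+f$, so $f$ is the heaviest edge of one of its cycles. That cycle is a union of paths $P(\sigma)$, and $f\ne e$ is the heaviest edge of the path containing it.
\end{proof}

We store $\MSF(G)$ in the dynamic trees of Sleator and Tarjan~\cite{ST83}. They support link, cut, connectivity and path maximum in $O(\log n)$ worst case time, which suffices to answer queries and to update the forest after an insertion. We shall also maintain a small skeleton satisfying the hypotheses of Lemma~\ref{lem:replace}. After the deletion of a forest edge we test each of its labels and link the lightest one, if any, that reconnects the two trees.

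\subsection{Messages}

A skeleton is changed by three kinds of {\em messages}. Each message has constant size and includes the labels of the edges it creates.
\begin{description}[noitemsep]
\item[$\SPROUT(x)$ : ] Make $x$ a vertex of the skeleton. The message specifies an {\em anchor} $z$, which is an existing vertex, a new isolated vertex, or a new vertex subdividing an edge $\sigma$. In the last case $P(\sigma)$ is split at $z$. The message also specifies a {\em tail}, a path of new edges and new vertices leading from $z$ to $x$. The tail is empty if $z=x$. The sprout is {\em short} if its tail has at most one edge.
\item[$\ADD(\sigma)$ : ] Add the edge $\sigma$.
\item[$\REMOVE(e)$ : ] Remove an edge whose path is the single edge $e$.
\end{description}

\begin{invariant}\label{inv:sprout}
Every $\ADD$ or $\REMOVE$ message is preceded, within the same update, by sprouts for both ends of its edge.
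\end{invariant}

An update of the edge $(u,v)$ is described on $G$ itself by three messages: $\SPROUT(u)$ and $\SPROUT(v)$, which change nothing, and then $\ADD$ or $\REMOVE$.

\section{A New Dynamic Connectivity Structure}\label{sect:structure}

The structure is assembled from {\em stages}. A stage is built on an input skeleton and defines a smaller output skeleton. From then on it translates messages about its input into messages about its output, in $O(1)$ time each.

\subsection{Cutting Stages}

A cutting stage is built from a set of edge-disjoint cycles of its input, called {\em witnesses}. It {\em drops} the heaviest edge of each witness. It also declares {\em loose} a maximal set of pairwise nonadjacent vertices of degree at most 1. Each input edge points to its witness, if it has one, and each witness points to its dropped edge. A witness is {\em live} until it is retired.

\begin{invariant}\label{inv:cut}
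The live witnesses are edge-disjoint cycles of the input, and the dropped edges are their heaviest edges. The loose vertices are pairwise nonadjacent and have degree at most 1 in the input. The output is the input without its dropped edges and loose vertices.
\end{invariant}

Suppose the input is a skeleton of $H$. By Lemma~\ref{lem:reduce} the output is a skeleton of $H$ minus the labels of the dropped edges. Each such label is the heaviest edge of a cycle of $H$, so this graph has the same minimum spanning forest as $H$.

\paragraph{Translating $\SPROUT(x)$.}
The incoming sprout will always be short. If its anchor $z$ subdivides an edge of a witness, both halves point to that witness. There are three special cases.
\begin{enumerate}[noitemsep]
\item {\em $z$ is loose.} It stops being loose. If it was isolated, we forward the sprout with $z$ as a new isolated anchor. Otherwise let $(a,z)$ be its edge.
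\item {\em $z$ subdivides an edge $(a,y)$ with $y$ loose.} Then $y$ stays loose, and $(a,z)$ is the half not incident to $y$.
\item {\em $z$ subdivides a dropped edge.} The half containing the old label stays dropped. Let $(a,z)$ be the other half.
\end{enumerate}
Whenever $(a,z)$ was defined, $a$ is already an output vertex. We emit a sprout with anchor $a$, whose tail is $(a,z)$ followed by the incoming tail. Outside the three cases we forward the sprout unchanged. In all cases the outgoing tail has at most two edges and $x$ is an output vertex.

\paragraph{Translating $\ADD$ and $\REMOVE$.}
No vertex becomes loose after the stage is built, so by Invariant~\ref{inv:sprout} neither end of the edge is loose. We forward every $\ADD$. We also forward $\REMOVE(e)$ if $e$ lies on no live witness. Otherwise we retire the witness of $e$. Let $\sigma=(a,b)$ be its dropped edge. If $\sigma=e$ we emit nothing. If $\sigma\ne e$ we return $\sigma$ to the output by emitting
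\[
\SPROUT(a),\quad \SPROUT(b),\quad \ADD(\sigma),\quad \REMOVE(e).
\]
The vertices $a$ and $b$ lay on a cycle and so are not loose. The two sprouts use them as existing anchors, with empty tails. Invariants~\ref{inv:sprout} and~\ref{inv:cut} are preserved.

\subsection{Smoothing Stages}

A smoothing stage {\em hides} a maximal set of pairwise nonadjacent loopless vertices of degree 2.

\begin{invariant}\label{inv:smooth}
The hidden vertices are pairwise nonadjacent, loopless, and of degree 2 in the input. The output is the input with these vertices suppressed.
\end{invariant}

By Lemma~\ref{lem:reduce}, the input and output are skeletons of the same graph. An output edge consists of at most two input edges, so its label is found in constant time.

Consider an incoming sprout with anchor $z$ and a tail of at most two edges. If $z$ is hidden, it stops being hidden, and in the output it subdivides the edge that ran through it. If $z$ subdivides an edge at a hidden vertex $y$, then in the output it subdivides the edge running through $y$. Any other anchor is forwarded unchanged. If the tail has two edges we hide its middle vertex, whose neighbors $z$ and $x$ are not hidden. Hence the outgoing sprout is short, and $x$ is an output vertex.

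After the stage is built, only new vertices become hidden. By Invariant~\ref{inv:sprout}, $\ADD$ and $\REMOVE$ never touch a hidden vertex, and we forward them unchanged.

\subsection{Rounds and Reducers}

A {\em round} is a cutting stage followed by a smoothing stage. It receives and emits only short sprouts, so rounds can be composed. The translation rules give the following bound.

\begin{lemma}\label{lem:additive}
Consider a chain of $p$ rounds whose first input is $G$. At any point of the chain, an insertion causes 3 messages and a deletion causes at most $3+3p$.
\end{lemma}

\begin{proof}
A stage turns each $\SPROUT$ or $\ADD$ into one message of the same kind. A round turns a $\REMOVE$ into at most one $\REMOVE$ and at most three other messages.
\end{proof}

The witnesses come from the next lemma, which is proved in Section~\ref{sect:pack} and Appendix~\ref{sect:degree}.

\begin{lemma}\label{lem:pack}
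For every $h\ge4$ there are an integer $Q(h)\ge14$ with $Q(h)=2^{O(\sqrt{\log h})}$ and a deterministic procedure $\PACK_h$ with the following property. Given any multigraph $K$ with $M\ge\frac54|V(K)|$ edges, it returns a set of edge-disjoint cycles in $O(Q(h)M)$ time. If $K$ has no $K_h$ minor, it returns at least $M/Q(h)$ cycles.
\end{lemma}

To build a round {\em with parameter $h$} on $K$, we take as witnesses the cycles returned by $\PACK_h$ if $|E(K)|\ge\frac54|V(K)|$, and the loops of $K$ otherwise.

\begin{lemma}\label{lem:round}
If $K$ has no $K_h$ minor, the initial output of this round has size at most $(1-\frac1{2Q(h)})|K|$.
\end{lemma}

\begin{proof}
If $\PACK_h$ is called, at least $|E(K)|/Q(h)\ge|K|/(2Q(h))$ edges are dropped. Otherwise at least $|V(K)|/6\ge2|K|/27$ vertices have degree at most 2. By maximality of the loose and hidden sets, each of them is loose, loses an edge in the cutting stage, is hidden, or is adjacent to a hidden vertex. Removing a vertex or an edge lowers the size by 1 and accounts for at most two of these vertices. A suppression lowers the size by 2 and accounts for at most three. So the size falls by at least $|K|/27$.
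\end{proof}

A {\em reducer} for $K$ is a chain of rounds whose initial output has size at most $|K|/4$. We construct one by making attempts $i=1,2,\ldots$ until one succeeds. Attempt $i$ builds $3Q(h_i)$ rounds with parameter $h_i=2^{2^i}$, in $O(Q(h_i)^2(|K|+1))$ time. If $K$ has no $K_{h_i}$ minor, the attempt succeeds by Lemma~\ref{lem:round}, because $e^{-3/2}<1/4$.

For the rest of this section, fix $h\ge4$ such that $G$ has had no $K_h$ minor so far. Every attempt made so far has $h_i\le h^2$. Let $Q=2^{O(\sqrt{\log h})}$ be the largest value of $Q(h_i)$ with $h_i\le h^2$. Every reducer then has at most $R=3Q$ rounds. The numbers $Q$ and $R$ are used only in the analysis.

\subsection{Creating and Destroying Reducers}

The output of a reducer grows as messages pass through it, so reducers must be replaced. Put $\lambda=\max\{4,\lceil\log_2(n+\hat m)\rceil\}$ and $j_0=\lceil\log_2\lambda\rceil$. We keep a clock. An update first sends its messages and repairs the forest. It then advances the clock, by one {\em tick} for an insertion and by $\lambda$ ticks for a deletion. Background work is done during the ticks.

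For $j_0\le j\le\lambda$ and $a\ge0$ there is a reducer $X_{j,a}$ in {\em tier} $j$. Its input is $G$ if $j=\lambda$. Otherwise its input is the output of its {\em parent} $X_{j+1,\lfloor a/2\rfloor}$. The reducers $X_{j,0}$ are built at initialization. For $a\ge1$, the reducer $X_{j,a}$ is born when the clock reaches $(a-1)2^j$, and its life has three phases.
\begin{description}[noitemsep]
\item[Construction : ] This phase lasts $2^{j-2}$ ticks, during which incoming messages are queued. The first half is spent copying the input as it was at the moment of birth. Attempt $i$ is then run on the copy, spread evenly over a $2^{-i-1}$ fraction of the phase. One tick may cover several attempts.
\item[Catching up : ] This phase also lasts $2^{j-2}$ ticks. Let $q$ be the length of the queue when it begins. We process $\lceil q/2^{j-2}\rceil$ queued messages per tick, and one more whenever a message arrives. At the end the queue is empty.
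\item[Current : ] Messages are processed on arrival.
\end{description}
Each $X_{j,a}$ is destroyed when the clock reaches $(a+1)2^j$, so a tier has two reducers at a time.

The reducer $X_{j+1,a}$ is current at all nonnegative times in $[(2a-1)2^j,(2a+2)2^j)$. This interval covers the lives of both its children. At time $\tau$ the reducers $X_{j,\lfloor\tau/2^j\rfloor}$, for $j_0\le j\le\lambda$, are all current and form a chain. We call its output the {\em final skeleton}. By Invariants~\ref{inv:cut} and~\ref{inv:smooth}, it is a skeleton of a subgraph that contains $\MSF(G)$. After the messages of an update it contains both ends of the updated edge. It is therefore the skeleton required in Section~\ref{sect:high}.

\paragraph{Representation.}
Vertices, edges and messages are records of constant size. A reducer keeps its initial output and the list of messages it has emitted, and a child makes its copy by reading a prefix of this transcript. A skeleton has at most two readers at a time, so each record has two pointer fields reserved for them. The records of a reducer are linked together and can be freed in constant time. Reducers in tier $j_0$ also keep a list of their current output edges.

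For tier $\lambda$ we keep a spare copy of $G$. Each construction first brings it forward to the moment of birth by applying at most $2^\lambda$ buffered updates. The edge records of $G$ are found through a balanced search tree, and are freed $2^{\lambda+1}$ ticks after their deletion.

\subsection{Running Time Analysis}

\begin{lemma}\label{lem:size}
Put $N_j=288R\cdot2^j$. During the life of a reducer in tier $j$, at most $18R\cdot2^j$ messages pass any point of it. Its input always has size at most $N_j$, and its output at most $N_{j-1}$.
\end{lemma}

\begin{proof}
There are at most $\lambda$ tiers. By Lemma~\ref{lem:additive}, an update causes at most $6R$ messages at any point for each tick by which it advances the clock. The updates that occur during one life account for at most $2^{j+1}+\lambda\le3\cdot2^j$ ticks. This proves the first claim.

The size bounds follow by downward induction on $j$, starting from $|G|\le2^\lambda$. A short sprout or an $\ADD$ increases the size by at most 4. Hence the output has size at most $N_j/4+72R\cdot2^j=N_{j-1}$.
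\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness was shown above and does not depend on $h$. In tier $j$, copying takes $O(N_j)$ time. Attempt $i$ takes $O(Q^2N_j)$ time and is spread over $2^{j-i-3}$ ticks. Since $2^i=O(\log h)$, construction costs $O(Q^3\log h)$ per tick. Catching up costs $O(R^2)$ per tick. Over all tiers, a tick therefore costs $O(Q^3\log h\log n)$.

At any time there are $O(R\lambda)$ stages. Passing the messages of an update through them takes $O(R\lambda)$ time for an insertion and $O(R^2\lambda^2)$ time for a deletion. The final skeleton has size at most $N_{j_0-1}=O(R\lambda)$, so testing its labels takes $O(R\log^2n)$ time. In total, an insertion takes $O(Q^3\log h\log n)$ time and a deletion takes $O(Q^3\log h\log^2n)$ time. Tier $j$ occupies $O(QN_j)$ space, which sums to $O(Q^2(n+\hat m))$.
\end{proof}

\section{Packing Cycles Quickly}\label{sect:pack}

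We now prove Lemma~\ref{lem:pack}. We use two known facts about a simple $N$-vertex graph with no $K_h$ minor.
\begin{description}[noitemsep]
\item[Sparsity~\cite{Kos84,Tho84} : ] It has at most $dN$ edges, for an integer $d=O(h\sqrt{\log h})$.
\item[Separators~\cite{AST90} : ] Removing some set of at most $h^{3/2}\sqrt N$ vertices leaves components with at most $2N/3$ vertices each.
\end{description}
Put $D=240d^2$. In this section $K_0$ is a multigraph with at most $M$ vertices, at most $M$ edges, maximum degree at most $D$, and at least $M/10$ edges outside a spanning forest. Appendix~\ref{sect:degree} reduces Lemma~\ref{lem:pack} to this case. The parameters are an integer $t$, chosen below, together with $k=2^t$ and $\Delta=16k\cdot36^t$.

\paragraph{Chunks.}
Compute a spanning forest, and put a {\em token} at each end of each non-tree edge. Call a tree {\em small} if it has fewer than $2\Delta$ tokens. If small trees hold at least half of the non-tree edges, we return one cycle from each small tree that has a non-tree edge. This gives at least $M/(20\Delta)$ cycles.

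Otherwise we discard the small trees. Much as in~\cite{Fre85,KKPT16}, we partition the edges and tokens of the other trees into {\em chunks}. A chunk is a subtree with between $2\Delta$ and $6\Delta$ tokens. Chunks may share vertices.

To form the chunks we work from the leaves up. At a vertex $v$ the items are its own tokens and, for each child, the leftover subtree at that child together with the edge to $v$. Each item has fewer than $2\Delta$ tokens. We collect items, and close a chunk whenever the collection has at least $2\Delta$ tokens. What remains is the leftover subtree at $v$. The leftover at the root is merged with a chunk that it touches.

Let $J_0$ be the multigraph whose vertices are the chunks and whose edges are the non-tree edges, each joining the chunks that hold its two tokens. It has $m_0\ge M/20$ edges and $N\le m_0/\Delta$ vertices.

\paragraph{The Sieve.}
We construct multigraphs $J_1,J_2,\ldots$ on the same $N$ vertices. The $m_i$ edges of $J_i$ stand for edge-disjoint trails of length $2^i$ in $J_0$. For $i=0,\ldots,t-1$ we do the following.
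\begin{enumerate}
\item Remove from $J_i$ a maximal edge-disjoint set of loops and parallel pairs. If these contain at least $m_i/2$ edges, {\em stop} and report them.
\item The remaining graph is simple. Orient it arbitrarily. Divide the edges entering each vertex into {\em blocks} of exactly $4k$ edges, discarding fewer than $4k$ at each vertex. The edges of a block start at distinct vertices, which we call its {\em sources}.
\item Color the vertices one at a time with $k$ colors. Give each vertex a color that minimizes the number of new monochromatic pairs of sources, summed over all blocks.
\item For each block and each color that occurs at least twice among its sources, choose two edges $(x,z)$ and $(y,z)$ of the block whose sources have that color. Join them into one edge $(x,y)$ of $J_{i+1}$. We call $z$ its {\em middle}.
\end{enumerate}
One step takes $O(k(m_i+N))$ time. If the sieve never stops, we return no cycles. We show first that the graphs $J_i$ lose edges slowly, and then that they fall apart quickly.

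\begin{lemma}\label{lem:many}
Every graph $J_i$ that is constructed has $m_i\ge m_0/36^i$.
\end{lemma}

\begin{proof}
Assume the bound for some $i<t$. Then $m_i\ge16kN$, so Step 2 discards at most $m_i/4$ edges. The number $B$ of blocks thus satisfies $4kB\ge m_i/4$.

Let $y_{\beta,c}$ be the number of sources of block $\beta$ with color $c$. When a vertex is colored, at most a $1/k$ fraction of the pairs that it completes are monochromatic. Therefore
\[
\sum_{\beta,c} y_{\beta,c}^2\;\le\;\frac{2B}{k}\binom{4k}{2}+4kB\;\le\;20kB .
\]
The numbers $y_{\beta,c}$ that are at least 2 sum to at least $4kB-kB=3kB$. By the Cauchy--Schwarz inequality there are at least $(3kB)^2/(20kB)\ge4kB/9\ge m_i/36$ of them. Each gives one edge of $J_{i+1}$.
\end{proof}

Call a multigraph {\em $(r,b)$-scattered} if deleting some set of at most $b$ {\em bad} edges leaves components with at most $r$ edges each.

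\begin{lemma}\label{lem:shrink}
If $J_i$ is $(r,b)$-scattered, then $J_{i+1}$ is $(r/(2k),\,b)$-scattered.
\end{lemma}

\begin{proof}
Let $P$ range over the components of $J_i$ without its bad edges, including isolated vertices. Let $b_P$ be the number of bad edges that Step 2 orients into a vertex of $P$. Then $\sum_P b_P\le b$, and at most $r+b_P$ edges in all are oriented into vertices of $P$.

Consider the edges of $J_{i+1}$ whose middle is in $P$. If $b_P>r$, declare all of them bad. There are at most $(r+b_P)/2\le b_P$ of them. If $b_P\le r$, declare bad those that contain a bad edge of $J_i$. Again there are at most $b_P$. So $J_{i+1}$ has at most $b$ bad edges.

Any other edge of $J_{i+1}$ has its middle in some $P$ with $b_P\le r$. Both of its ends are in $P$ as well, and they have the same color. Hence a component formed by such edges lies within one color class of one such $P$. There are at most $2r/(4k)$ blocks at the vertices of $P$, and each gives at most one edge of that color.
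\end{proof}

\begin{lemma}\label{lem:scatter}
If $K_0$ has no $K_h$ minor, then $J_0$ is $(r,b)$-scattered with $r=h^{O(1)}2^{O(t)}$ and $b<m_0/36^t$.
\end{lemma}

\begin{proof}
Apply the separator theorem recursively to $K_0$ until every component has at most $\rho$ vertices. When a component with $s>\rho$ vertices is split, charge $h^{3/2}/\sqrt s$ to each of its vertices. The values of $s$ seen by one vertex fall by a factor of at least $3/2$ each time, so its total charge is at most $6h^{3/2}/\sqrt\rho$. Mark every edge incident to a removed vertex. At most $6Dh^{3/2}M/\sqrt\rho$ edges are marked, and the unmarked edges form components with at most $D\rho$ edges each.

Declare an edge of $J_0$ bad if it is marked, or if it is incident to a chunk containing a marked edge. Chunks are edge-disjoint, so each marked edge causes at most $6\Delta$ bad edges. Each component formed by the other edges of $J_0$ lies within one unmarked component of $K_0$. Choose $\sqrt\rho=721\cdot36^t\Delta Dh^{3/2}$. Then
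\[
b\le\frac{36\Delta Dh^{3/2}M}{\sqrt\rho}<\frac{M}{20\cdot36^t}\le\frac{m_0}{36^t}
\qquad\mbox{and}\qquad r=D\rho=h^{O(1)}2^{O(t)}.\qedhere
\]
\end{proof}

\paragraph{Termination.}
Since $(2k)^t=2^{t(t+1)}$, we can choose $t=O(\sqrt{\log h})$ so that $(2k)^t>r$. Suppose that $K_0$ has no $K_h$ minor and the sieve does not stop. By Lemmas~\ref{lem:shrink} and~\ref{lem:scatter}, $J_t$ is $(r',b)$-scattered with $r'<1$. All its edges are then bad, so $m_t\le b<m_0/36^t$. This contradicts Lemma~\ref{lem:many}. The sieve therefore stops. It reports at least $m_0/(4\cdot36^t)$ edge-disjoint closed trails of $J_0$, each of length at most $2^t$.

\paragraph{Recovering the Cycles.}
A trail visits at most $2^t$ chunks, and a chunk is visited by at most $6\Delta$ trails. A greedy choice thus keeps at least a $1/(6\Delta2^t)$ fraction of the trails, no two of which share a chunk. Each chosen trail extends through its chunks to a closed walk of $K_0$ that uses some non-tree edge exactly once. This walk contains a cycle, which we find by a graph search in the union of the trail and its chunks. These unions are edge-disjoint. Hence the cycles are edge-disjoint, and the searches take $O(M)$ time in total.

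We obtain at least $M/Q(h)$ cycles, where $Q(h)=480\Delta\cdot72^t=2^{O(\sqrt{\log h})}$. On every input the running time is $O(tkM)=O(Q(h)M)$.

\appendix

\section{Removing the Degree Bound}\label{sect:degree}

Let $K$ be as in Lemma~\ref{lem:pack}. Splitting its vertices could create large clique minors, so we treat high degrees separately. Call a vertex a {\em hub} if its degree exceeds $D$. The number of hubs is $s\le2M/D$. Let $K_0$ be $K$ without its hubs, and compute a spanning forest of $K_0$. If there are at least $M/10$ non-tree edges, we apply Section~\ref{sect:pack} to $K_0$.

Assume there are fewer. Let $x$ be the number of edges of $K$ incident to hubs, and let $c$ be the number of components of $K_0$. Then
\[
x-c\;\ge\; M-M/10-|V(K_0)|\;\ge\; M/10 .
\]
Subdivide each edge with both ends at hubs, and add the new vertex to $K_0$. This raises $x$ and $c$ equally, and it creates no $K_h$ minor because $h\ge4$.

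Start a path along each edge from a hub into $K_0$, and process the forest from the leaves up. If exactly one path reaches a vertex, extend it to the parent, or discard it if the vertex is a root. If two or more paths reach a vertex, they end there, and we call the vertex a {\em center}. At most $c$ paths are discarded. At least $M/10$ remain, and we call them {\em legs}. The legs are internally vertex-disjoint paths between hubs and centers.

Pair up the legs at each center. First pair legs that lead to the same hub, for as long as possible, and then pair the rest arbitrarily. Every center has at least two legs, so there are at least $M/30$ pairs. A pair of the first kind is a cycle. A pair of the second kind is a path between two distinct hubs, and we match such paths with equal ends to form further cycles. All these cycles are edge-disjoint, and with radix sorting they are found in $O(M)$ time.

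Suppose now that $K$ has no $K_h$ minor. At most one path per pair of hubs is unmatched, so we count the pairs of hubs that occur. The legs in pairs of the second kind form a simple bipartite graph on the hubs and centers, which has no $K_h$ minor. Suppose that $p$ centers have more than $2d$ of these legs, with $q$ legs among them. Then $2dp\le q\le d(p+s)$, so $q\le2ds$. These centers give at most $ds$ paths.

Every other center gives at most $d$ paths, which we number from 1. For each $i\le d$, the paths numbered $i$ are internally disjoint. They form a minor on the hubs, and so join at most $ds$ distinct pairs of hubs. Altogether at most $ds+d^2s\le4d^2M/D=M/60$ paths are unmatched. We obtain at least $M/120\ge M/Q(h)$ cycles, which completes the proof of Lemma~\ref{lem:pack}.

\section{Classes with Large Clique Minors}\label{sect:large}

The following observation shows that an extension of our polylogarithmic bound even to subgraphs of three-dimensional grids would settle the general problem.

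\begin{lemma}
Let $\mathcal C$ be a graph class closed under subgraphs. Suppose that for every $h$ one can construct, in time polynomial in $h$, a graph $W\in\mathcal C$ together with the branch sets of a $K_h$ minor. If $\mathcal C$ has a deterministic connectivity structure with polynomial preprocessing time and polylogarithmic worst case time per operation, then so does the class of all graphs.
\end{lemma}

\begin{proof}
To simulate a graph on $h$ vertices, start with the subgraph of $W$ consisting of a spanning tree of each branch set. Tabulate one edge of $W$ between each two branch sets. An update of $(i,j)$ becomes an update of the tabulated edge between branch sets $i$ and $j$. A query is asked of any representatives of the two branch sets. Finally, $\log|V(W)|=O(\log h)$.
\end{proof}

For example, the $h\times h\times2$ grid has a $K_h$ minor whose $i$th branch set is row $i$ of the upper layer together with column $i$ of the lower layer.

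\section{Summary of Earlier Bounds}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\multicolumn{3}{c}{\sc Deterministic Worst Case Structures}\\
{\sc Ref.} & {\sc Update Time} & {\sc Graphs}\\\hline
\cite{Fre85,EGIN97} & $O(\sqrt n)$ & All\\
\cite{KKPT16} & $O(\sqrt{n(\log\log n)^2/\log n})$ & All\\
\cite{CGL20,GRST21,MP25} & $n^{o(1)}$ & All\\
\cite{ST83,EIT92} & $O(\log n)$ & Forests; embedded planar graphs\\
\cite{EGIS96} & $O(\log^2n)$ & Planar\\
{\bf new} & $2^{O(\sqrt{\log h})}\log^2n$ & No $K_h$ minor so far, $h$ unknown\\\hline
\\
\multicolumn{3}{c}{\sc Other Guarantees for All Graphs}\\
{\sc Ref.} & {\sc Update Time} & {\sc Notes}\\\hline
\cite{HLT01} & $O(\log^2n)$ & Deterministic, amortized\\
\cite{KKM13,GKKT15} & $O(\log^4n)$ & Monte Carlo, worst case\\
\cite{MP25} & $\log^{O(1)}n$ & Las Vegas, expected per update\\
\cite{MPY26} & $\log^{O(1)}n$ & Randomized, worst case\\\hline
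\end{tabular}
\caption{\label{table:prior}Selected update times for dynamic connectivity.}
\end{table}

\begin{thebibliography}{99}\small
\bibitem{AST90} N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. {\em J. Amer. Math. Soc.}, 1990.
\bibitem{BKW03} A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. {\em J. ACM}, 2003.
\bibitem{CGP18} T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. {\em FOCS}, 2018.
\bibitem{CGL20} J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. {\em FOCS}, 2020.
\bibitem{EGIN97} D. Eppstein, Z. Galil, G. Italiano, A. Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. {\em J. ACM}, 1997.
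\bibitem{EGIS96} D. Eppstein, Z. Galil, G. Italiano, T. Spencer. Separator based sparsification I: planarity testing and minimum spanning trees. {\em J. Comput. Syst. Sci.}, 1996.
\bibitem{EIT92} D. Eppstein, G. Italiano, R. Tamassia, R. Tarjan, J. Westbrook, M. Yung. Maintenance of a minimum spanning forest in a dynamic plane graph. {\em J. Algorithms}, 1992.
\bibitem{Fre85} G. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. {\em SIAM J. Comput.}, 1985.
\bibitem{GKKT15} D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv, 2015.
\bibitem{GRST21} G. Goranci, H. R\"acke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. {\em SODA}, 2021.
\bibitem{HK99} M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. {\em J. ACM}, 1999.
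\bibitem{HLT01} J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. {\em J. ACM}, 2001.
\bibitem{KKM13} B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. {\em SODA}, 2013.
\bibitem{KKPT16} C. Kejlberg-Rasmussen, T. Kopelowitz, S. Pettie, M. Thorup. Faster worst case deterministic dynamic connectivity. {\em ESA}, 2016. arXiv:1507.05944.
\bibitem{Kos84} A. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. {\em Combinatorica}, 1984.
\bibitem{LSY19} Y. Liu, S. Sachdeva, Z. Yu. Short cycles via low-diameter decompositions. {\em SODA}, 2019.
\bibitem{MP25} S. Meierhans, M. Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297.
\bibitem{MPY26} S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491.
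\bibitem{MR85} G. Miller, J. Reif. Parallel tree contraction and its application. {\em FOCS}, 1985.
\bibitem{NSW17} D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. {\em FOCS}, 2017.
\bibitem{OvL81} M. Overmars, J. van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. {\em Inform. Process. Lett.}, 1981.
\bibitem{PY19} M. Parter, E. Yogev. Optimal short cycle decomposition in almost linear time. {\em ICALP}, 2019.
\bibitem{ST83} D. Sleator, R. Tarjan. A data structure for dynamic trees. {\em J. Comput. Syst. Sci.}, 1983.
\bibitem{Tho84} A. Thomason. An extremal function for contractions of graphs. {\em Math. Proc. Cambridge Philos. Soc.}, 1984.
\end{thebibliography}

\end{document}
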